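\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\IS}{\mathit{IS}}
\newcommand{\ISC}{\mathit{IS}^{\mathrm{cnf}}}
\newcommand{\Deg}{\mathit{Deg}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Hr}{\widetilde{H}}

\title{The Polynomial Calculus Complexity of\\ Independent Sets in Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, including the leading constant, the degree that polynomial
calculus (PC) needs to certify that a dense random graph has no independent set
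or clique of size~$k$. For $G(n,1/2)$ and
$(2+\varepsilon)\log_2 n\le k\le n^{1-\varepsilon}$, the block encoding of this
problem has refutation degree $(1+o(1))\log_2(n/k)$ over all fields
simultaneously. Its PC size is $n^{\Theta(\log n)}$, where we determine the
constant in the exponent to within a factor of~$2$. The proof replaces
expansion by a random sampling argument in integer homology.

For sparser graphs, of average degree~$d$, we show that polynomial calculus
resolution (PCR) needs size $\exp(n/(d\,\mathrm{polylog}\,d))$ to certify any
constant-factor approximation of the independence number. This is optimal up to
the polylogarithmic factor. It answers the question in [Mik\v{s}a and
Nordstr\"om~'15] of whether the formulas of [Beame et al.~'07] are hard for
polynomial calculus.
\end{abstract}

\section{Introduction}

A random graph almost surely has no large independent set. The reason is a
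one-line probability calculation, but the calculation gives no certificate for
any particular graph. Proof complexity lets us ask how long such a certificate
must be when the method of reasoning is fixed. In this paper the method is
algebraic.

\subsection{Polynomial Calculus}

\emph{Polynomial calculus (PC)}~\cite{CEI96} models Gr\"obner basis
computations. It refutes a system of polynomial equations over a field by
deriving the constant~$1$. \emph{Polynomial calculus resolution
(PCR)}~\cite{ABRW02} adds a formal variable for each negated literal and thereby
simulates resolution. The main complexity measures are degree and size, and
sufficiently large degree forces large size~\cite{IPS99}.

The main general technique for degree lower bounds over arbitrary fields is due
to Alekhnovich and Razborov~\cite{AR03}, building on~\cite{Raz98}. Mik\v{s}a and
Nordstr\"om~\cite{MN15} extended it to formulas whose clauses and variables can
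be clustered into an expander. They asked whether the technique, or a
modification of it, could handle colouring and independent set formulas.
Colouring of sparse random graphs has since been shown to be hard~\cite{CRNPR23}.
These arguments rely on satisfying one constraint without touching the others.
This is not possible in a dense graph, where choosing one vertex rules out a
constant fraction of all vertices.

\subsection{Independent Set and Clique Formulas}

We use the \emph{block encoding} of Beame, Impagliazzo and
Sabharwal~\cite{BIS07}. The vertices are split into $k$ equal blocks, and the
formula claims that some independent set has a vertex in every block.
Complementing the graph gives the clique formula. The usual encoding of an
independent set as a map from $[k]$ to the vertices restricts to the block
encoding, so lower bounds carry over to it.

For resolution on random graphs of suitable density, a lower bound
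$\exp(n^{\Omega(1)})$ for $n^{5/6}\ll k\le n/3$ was proved in~\cite{BIS07}, and
Pang~\cite{Pan19} proved $\exp(\Omega(k^{1-\varepsilon}))$ for $k=n^c$, $c<1/3$.
Bounds of the form $n^{\Omega(k)}$ are known for regular
resolution~\cite{ABRLNR21}, where an extension to polynomial calculus is
suggested as a further goal. Similar bounds hold for Sherali--Adams with bounded
coefficients~\cite{RPR24}. There are also lower bounds for worst-case
graphs~\cite{Ats26} and for a binary encoding~\cite{LPRT17,REGJR26}.

Over the reals, sum-of-squares simulates polynomial calculus~\cite{Ber18}. Lower
bounds for planted clique such as~\cite{BHKKMP19} therefore bear on PC degree,
but they stop at $k\approx\sqrt n$ and do not give the leading constant. In
positive characteristic we know of no earlier lower bound for these formulas on
random graphs.

\subsection{Our Results}

Let $G\sim G(n,q)$, and let $p=1-q$ be the probability of a non-edge. We write
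$\IS(G,k)$ for the block encoding as a system of equations and $\ISC(G,k)$ for
the CNF version (see Section~\ref{sec:prelim}). Our main result is the
following.

\begin{theorem}\label{th:dense}
Let $L=\log_{1/p}(n/k)$. Suppose that $L\to\infty$, that $L\ln n=(n/k)^{o(1)}$,
and that $k\ge(2+\varepsilon)L$ for a constant $\varepsilon>0$. Then
asymptotically almost surely the following hold over all fields simultaneously.
\begin{enumerate}
\item The least degree of a PC refutation of $\IS(G,k)$ is $(1+o(1))L$.
\item The least size of a PC refutation of $\IS(G,k)$ lies between
$(n/k)^{(1/4-o(1))L}$ and $(n/k)^{(1/2+o(1))L}$.
\end{enumerate}
\end{theorem}

The condition $k\ge(2+\varepsilon)L$ is the first-moment condition for
unsatisfiability. For $G(n,1/2)$ the theorem covers all $k$ from
$(2+\varepsilon)\log_2n$ to $n^{1-\varepsilon}$. Near the threshold the degree
is half the independence number. At $k=\sqrt n$, where spectral certificates
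begin to work, nothing changes for Gr\"obner basis computations.

Our second result concerns sparser graphs and the stronger system PCR.

\begin{theorem}\label{th:sparse}
Let $kq\ge1$ and $\lambda=\lceil3+\ln(kq)\rceil$. Asymptotically almost surely
the following hold over all fields simultaneously.
\begin{enumerate}
\item If $\lambda\le n/k$ and $kq^2\lambda^3\to0$, then PCR refutations of
$\ISC(G,k)$ have size $\exp\bigl(\Omega(1/(kq^2\lambda^3))\bigr)$.
\item If $nq$ is constant and $k\le n/3$, then they have size $\exp(\Omega(n))$.
\end{enumerate}
\end{theorem}

Write $d=nq$, and let $d$ be at least a large constant and $o(n)$. The
independence number is then $\Theta(n\ln d/d)$. For $k$ of this order the first
bound reads
\begin{equation}
 \exp\left(\Omega\left(\frac{n}{d\,\ln d\,(\ln\ln d)^3}\right)\right),
\end{equation}
while backtracking through all independent sets takes size
$\mathrm{poly}(n)\exp(O(n\ln^2d/d))$. In this range of $k$ the bound also
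improves on~\cite{Pan19} for resolution, and it covers the densities between
those of \cite{Pan19} and~\cite{BIS07}.

We do not obtain a superpolynomial PCR lower bound for $G(n,1/2)$. The size
bound in Theorem~\ref{th:dense} is for PC only.

Theorem~\ref{th:sparse} is proved by a short adaptation of~\cite{AR03,MN15}.
Theorem~\ref{th:dense} needs a different method. We reduce it to the vanishing
of homology groups of random multipartite flag complexes. For ordinary random
flag complexes in a fixed dimension~$j$, Kahle showed that integer homology
vanishes above density $n^{-1/(2j+1)+o(1)}$~\cite{Kah09} and rational homology
above the optimal density $n^{-1/(j+1)+o(1)}$~\cite{Kah14}. See~\cite{Flag26}
for a recent improvement of the first exponent. For our purposes, a bound of the
first kind loses a factor of~$2$ and one of the second kind misses finite
fields. We obtain the optimal exponent over the integers, in growing dimension.
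The idea of reducing the rank by repeated random trials, and then removing
torsion by means of a determinant bound, comes from the work of Hoffman, Kahle
and Paquette~\cite{HKP17} on Linial--Meshulam complexes. The additional step
here is to show that the link of one random vertex removes nearly as large a
fraction of the homology as the fraction of faces it contains.

\subsection{Organization of This Paper}

Section~\ref{sec:prelim} gives the definitions. Section~\ref{sec:method}
develops the homological method. Section~\ref{sec:appl} proves the two theorems,
and Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

We identify $1$ with true and work with multilinear polynomials over a
field~$\F$, that is, modulo $x^2-x$ for every variable~$x$.

\begin{definition}[Polynomial calculus \cite{CEI96,ABRW02}]
A \emph{PC derivation} from a set of axioms is a sequence of polynomials, each
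of which is an axiom, a linear combination of two earlier polynomials, or the
product of an earlier polynomial and a variable. A \emph{refutation} is a
derivation of~$1$. Its \emph{degree} is the largest degree of a line, and its
\emph{size} is the total number of monomials. In \emph{PCR} every variable $x$
has a twin $\bar x$ and an axiom $x+\bar x-1$.
\end{definition}

A clause is encoded as the product of the negations of its literals.
Substituting $1-x$ for $\bar x$ shows that PC and PCR have the same least
refutation degree, which we denote by $\Deg(\cdot)$. Assigning values to
variables turns a refutation into a refutation of the restricted axioms, without
increasing size or degree.

\begin{theorem}[\cite{IPS99}]\label{th:ips}
If an unsatisfiable CNF formula $F$ has $N$ variables and width $W\le\Deg(F)$,
then its PCR refutations have size $\exp\bigl(\Omega((\Deg(F)-W)^2/N)\bigr)$.
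\end{theorem}

Fix a partition of the vertices into \emph{blocks} $V_1,\dots,V_k$ of size
$b=n/k$. We write as if $k$ divides~$n$. Otherwise, use $\lfloor n/k\rfloor$ in
the lower bounds and $\lceil n/k\rceil$ in the upper bounds. The system
$\IS(G,k)$ has the axioms
\begin{align}
 &x_ux_v &&\text{for $u\ne v$ adjacent or in the same block,}\label{eq:edge}\\
 &1-\textstyle\sum_{v\in V_i}x_v &&\text{for $i\in[k]$.}\label{eq:block}
\end{align}
The formula $\ISC(G,k)$ has the clauses $\neg x_u\vee\neg x_v$ in place
of~\eqref{eq:edge} and $\bigvee_{v\in V_i}x_v$ in place of~\eqref{eq:block}.
Edges inside a block have no effect and are ignored from now on.

A \emph{face} is an independent set with at most one vertex in each block. For
$J\subseteq[k]$, a \emph{$J$-face} is a face that meets exactly the blocks
in~$J$. We write $V_J=\bigcup_{i\in J}V_i$ and
$x_\gamma=\prod_{v\in\gamma}x_v$.

We use two standard tail bounds for a binomial variable $X$ with mean~$\nu$:
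\begin{equation}\label{eq:chernoff}
 \Pr[X\le(1-\delta)\nu]\le e^{-\delta^2\nu/2},
 \qquad \Pr[X\ge m]\le(e\nu/m)^m\quad(m\ge\nu).
\end{equation}

\section{A Homological Method for Degree Lower Bounds}\label{sec:method}

The aim of this section is the following bound.

\begin{theorem}\label{th:technical}
Let $0<\delta\le1/2$, and let $D$ be a positive integer such that
\begin{equation}\label{eq:condition}
 b\;\ge\;14\,\delta^{-3}D\ln n\cdot\bigl((1-\delta)p\bigr)^{-D}.
\end{equation}
Then with probability at least $1-n^{-D}$, every refutation of $\IS(G,k)$ over
every field has degree at least~$D$.
\end{theorem}

\subsection{Designs and Spherical Boxes}

Designs are the dual objects used for Nullstellensatz lower
bounds~\cite{Bus98}. They give PC lower bounds when all of them can be extended.

\begin{definition}[Design]
An \emph{$r$-design} is a linear functional $\mu$ on polynomials of degree at
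most $r$ such that $\mu(x_\gamma)=0$ whenever $\gamma$ is not a face, and
\begin{equation}\label{eq:design}
 \mu(x_\gamma)=\sum_{v\in V_i}\mu(x_\gamma x_v)
 \qquad\text{whenever $|\gamma|<r$ and $\gamma\cap V_i=\emptyset$.}
\end{equation}
\end{definition}

\begin{lemma}\label{lem:design}
Suppose that for $1\le r\le D$ every $(r-1)$-design extends to an $r$-design.
Then every refutation of $\IS(G,k)$ has degree at least~$D$.
\end{lemma}

\begin{proof}
If $\mu$ is a $D$-design, then $P\mapsto\mu(x_uP)$ is a $(D-1)$-design. Indeed,
for $u\notin V_i$ its equation~\eqref{eq:design} is the equation of $\mu$ for
$\gamma\cup\{u\}$, and for $u\in V_i$ only the term $v=u$ contributes.

We claim that every line in a derivation of degree at most $D-1$ is annihilated
by all $(D-1)$-designs. This is clear for axioms and linear combinations. If it
holds for $P$ and $\mu$ is a $(D-1)$-design, extend $\mu$ to a $D$-design. The
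previous paragraph then gives $\mu(x_uP)=0$. Finally, the $0$-design with
$\mu(1)=1$ extends to a $(D-1)$-design, so $1$ is not a line.
\end{proof}

A \emph{box} with $t\ge1$ \emph{sides} is a tuple $Y=(Y_1,\dots,Y_t)$ of subsets
of distinct blocks. The faces contained in $Y_1\cup\dots\cup Y_t$ form a
simplicial complex $\Delta(Y)$ of dimension at most $t-1$. We use reduced
homology with integer coefficients, so the empty face has dimension~$-1$, and we
orient faces by the order of the blocks. Let
\[
 Z(Y)=\Hr_{t-1}(\Delta(Y))
\]
be the group of top-dimensional cycles. Shrinking the sides of $Y$ gives a
subgroup of $Z(Y)$.

\begin{definition}[Spherical box]
A box $Y$ with $t$ sides is \emph{spherical} if $\Hr_j(\Delta(Y))=0$ for all
$j\le t-2$.
\end{definition}

Thus a box with one side is spherical if and only if that side is non-empty.

\begin{lemma}\label{lem:extend}
If the box $(V_i)_{i\in J}$ is spherical for every $J$ of size $r$, then over
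every field each $(r-1)$-design extends to an $r$-design.
\end{lemma}

\begin{proof}
We must define $\mu$ on the $J$-faces for $|J|=r$. Each new
equation~\eqref{eq:design} involves only one such set, so we fix
$J=\{i_1<\dots<i_r\}$. Consider the $(r-2)$-chain
\[
 c=\sum_{j=1}^r(-1)^{j-1}
 \sum_{\gamma\text{ a }(J\setminus\{i_j\})\text{-face}}\mu(x_\gamma)\,\gamma .
\]
Let $\sigma$ be a $(J\setminus\{i_j,i_l\})$-face with $j<l$.
By~\eqref{eq:design}, its coefficient in $\partial c$ is
\[
 \bigl((-1)^{(j-1)+(l-2)}+(-1)^{(l-1)+(j-1)}\bigr)\mu(x_\sigma)=0 .
\]
By the universal coefficient theorem, the homology of a spherical box vanishes
in dimension $r-2$ also over~$\F$. Hence $c=\partial z$ for some $\F$-linear
combination $z$ of $J$-faces. Let $\mu(x_\gamma)$ be the coefficient of $\gamma$
in~$z$. The equation $\partial z=c$ is then exactly~\eqref{eq:design}.
\end{proof}

\subsection{Some Properties of Cycles}

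For a vertex $v$ outside the blocks of $Y$, the \emph{link} $Y^v$ is the box
obtained by deleting the neighbours of $v$ from all sides. The first lemma
describes what happens when a side is added.

\begin{lemma}\label{lem:peel}
Let $Y$ have $t\le b$ sides, let $W$ be a subset of another block, and put
$Q=Z(Y)\big/\sum_{v\in W}Z(Y^v)$.
\begin{enumerate}
\item If $Y$ and all links $Y^v$, $v\in W$, are spherical and $Q=0$, then
$(Y,W)$ is spherical.
\item If $Q$ is finite, then $\log_2|Q|\le b^{t+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $\Delta(Y,W)$ is obtained from $\Delta(Y)$ by attaching a cone over
each $\Delta(Y^v)$. The long exact sequence of the pair therefore reads
\[
 \bigoplus_{v\in W}\Hr_j(\Delta(Y^v))\to\Hr_j(\Delta(Y))\to
 \Hr_j(\Delta(Y,W))\to\bigoplus_{v\in W}\Hr_{j-1}(\Delta(Y^v)),
\]
where the first map is induced by the inclusions, up to signs. Under the
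assumptions of part~1 and for $j\le t-1$, the first map is onto and the last
group is zero. This proves part~1.

For $j=t-1$ the sequence always embeds $Q$ in $\Hr_{t-1}(\Delta(Y,W))$, which is
a subgroup of the cokernel of the top boundary matrix of $\Delta(Y,W)$. This
matrix has at most $b^{t+1}$ columns, each of Euclidean length $\sqrt{t+1}$. The
order of the torsion subgroup of the cokernel divides every non-zero minor of
maximal size. By Hadamard's inequality it is at most $(t+1)^{b^{t+1}/2}$, which
gives part~2.
\end{proof}

The second lemma says that a small spherical part of one side is enough to
separate the contributions of the remaining vertices in that side.

\begin{lemma}\label{lem:core}
Fix a side $Y_j$ of a box $Y$ with $t$ sides. For $C\subseteq Y_j$, let $Y[C]$
be the box in which this side is replaced by~$C$. If $Y[C]$ is spherical, then
\[
 Z(Y)=\sum_{u\in Y_j}Z\bigl(Y[C\cup\{u\}]\bigr).
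\]
\end{lemma}

\begin{proof}
Write $z\in Z(Y)$ as $z_0+\sum_{u\in Y_j\setminus C}z_u$, where $z_u$ collects
the faces containing $u$ and $z_0$ is a chain in $\Delta(Y[C])$. Since
$\partial z=0$, no face in $\partial z_u$ contains~$u$. So $\partial z_u$ is a
$(t-2)$-cycle in $\Delta(Y[C])$, and it equals $\partial c_u$ for a chain $c_u$
in that complex. Then $z_u-c_u\in Z(Y[C\cup\{u\}])$, and the remainder
$z_0+\sum_uc_u$ lies in $Z(Y[C])$.
\end{proof}

We measure abelian groups by a function $\ell$, which is either the rank (for
finitely generated groups) or $\log_2$ of the order (for finite groups). In both
cases $\ell$ is additive on short exact sequences, and its values are $0$ or at
least~$1$.

\begin{observation}\label{obs:sample}
Let $H_1,\dots,H_m$ be subgroups of a group on which $\ell$ is defined. If a
random set $I\subseteq[m]$ contains each index with probability at least $\rho$,
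then $\E\,\ell\bigl(\sum_{i\in I}H_i\bigr)\ge
\rho\,\ell\bigl(\sum_{i\in[m]}H_i\bigr)$.
\end{observation}

\begin{proof}
Let $a_i=\ell\bigl(H_i/(H_i\cap\sum_{i'<i}H_{i'})\bigr)$. By additivity
$\sum_ia_i=\ell(\sum_iH_i)$. Omitting some of the earlier subgroups can only
enlarge these quotients, so $\ell(\sum_{i\in I}H_i)\ge\sum_{i\in I}a_i$.
\end{proof}

\subsection{Proof Strategy}

We prove that random boxes are spherical by adding one side at a time. By
Lemma~\ref{lem:peel} we need the links of the new vertices to generate $Z(Y)$. A
link contains a $p^t$ fraction of the top faces, so we want it to capture about
a $p^t$ fraction of any quotient of $Z(Y)$. Following individual cycles cannot
show this, because a non-zero cycle has at least $2t$ vertices and survives with
probability at most $p^{2t}$.

Instead we thin out the sides one after another. In each side we first reveal a
small part of the surviving vertices. If this part gives a spherical box, then
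Lemma~\ref{lem:core} and Observation~\ref{obs:sample} show that thinning costs
only a factor close to~$p$. This requires an induction hypothesis that allows
one short side. We always treat the short side as the one being added, so that
short sides do not accumulate.

\subsection{Putting the Pieces Together}

Fix $0<\delta\le1/2$ and $M\ge2/\delta$, and put
\[
 \rho=(1-\delta)p,\qquad m_t=M\rho^{-t},\qquad\eta=e^{-\delta^3M/2}.
\]
Call a box with $t$ sides \emph{large} if one side has at least $\delta m_t$
vertices and all other sides have at least $m_t$ vertices.

\begin{lemma}\label{lem:main}
A fixed large box with $t$ sides fails to be spherical with probability at most
$b^{6t}\eta$.
\end{lemma}

\begin{proof}
For $t=1$ the box is always spherical. Assume the claim for $t$ and consider a
large box with $t+1$ sides. The order of the sides is irrelevant, so we may
write it as $(Y,W)$ with $|Y_j|\ge m_{t+1}$ for $j\le t$ and
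$|W|\ge\delta m_{t+1}$. Since $b\ge m_t\ge M(1+\delta t)$, we have $b\ge2$,
$t\le b$ and $\rho^{-t}\le b$. Let $G'$ be the graph induced on the sides
of~$Y$.

\emph{The distribution of a link.}
The links $Y^v$, $v\in W$, are independent of each other and of~$G'$. Each is
distributed as $(N_1,\dots,N_t)$, where $N_j$ contains each vertex of $Y_j$
independently with probability~$p$. We generate $N_j$ as the union of two
independent random sets $C_j$ and $N_j'$, of densities $\delta p$ and
$(p-\delta p)/(1-\delta p)\ge\rho$. Define
\begin{align*}
 B_j&=(N_1,\dots,N_{j-1},N_j,Y_{j+1},\dots,Y_t) &&(0\le j\le t),\\
 B_j^*&=(N_1,\dots,N_{j-1},C_j,Y_{j+1},\dots,Y_t) &&(1\le j\le t).
\end{align*}
Thus $B_0=Y$, and $B_t$ is the link.

By~\eqref{eq:chernoff}, each of the inequalities $|N_j|\ge m_t$ and
$|C_j|\ge\delta m_t$ fails with probability at most~$\eta$. So each box $B_j$
and $B_j^*$ is large except with probability $t\eta$. These boxes are chosen
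independently of $G'$, and by induction each fails to be spherical with
probability at most
\[
 \xi=(b^{6t}+t)\eta\le b^{6t+1}\eta .
\]
Let $\beta(G')=\sum_{j=1}^t\Pr[B_j^*\text{ is not spherical}\mid G']$, and call
$G'$ \emph{good} if $\beta(G')\le\rho^t/2$. By Markov's inequality, $G'$ is good
except with probability $2t\rho^{-t}\xi\le2b^2\xi$.

\emph{The effect of one link.}
Fix a good $G'$ and a subgroup $U\subseteq Z(Y)$ for which $\ell(Z(Y)/U)$ is
defined. Put $g_j=\ell\bigl((U+Z(B_j))/U\bigr)$, so that $g_0=\ell(Z(Y)/U)$.
Condition on $N_1,\dots,N_{j-1}$ and~$C_j$. If $B_j^*$ is spherical, then
Lemma~\ref{lem:core} writes $Z(B_{j-1})$ as a sum of subgroups indexed by
$u\in Y_j$, and $Z(B_j)$ contains those with $u\in N_j'$. Applying
Observation~\ref{obs:sample} to their images modulo $U$ shows that the
conditional expectation of $g_j$ is at least $\rho g_{j-1}$. As
$g_{j-1}\le g_0$, it follows that
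\[
 \E\,g_j\ \ge\ \rho\,\E\,g_{j-1}-g_0\Pr[B_j^*\text{ is not spherical}\mid G'].
\]
Iterating gives $\E\,g_t\ge(\rho^t-\beta(G'))g_0\ge\rho^tg_0/2$. By additivity,
\begin{equation}\label{eq:decay}
 \E\,\ell\bigl(Z(Y)/(U+Z(Y^v))\bigr)\le(1-\rho^t/2)\,\ell\bigl(Z(Y)/U\bigr).
\end{equation}

\emph{The effect of all links.}
Split $W$ into two parts with at least $\delta m_{t+1}/3$ vertices each. Start
with $U=0$ and add the groups $Z(Y^v)$ to $U$ one at a time.
By~\eqref{eq:decay}, each part multiplies the expectation of $\ell(Z(Y)/U)$ by
at most
\[
 \exp(-\rho^t\delta m_{t+1}/6)\le e^{-\delta M/6}\le\eta .
\]
For the first part let $\ell$ be the rank, which is initially at most $b^t$.
Except with probability $b^t\eta$ the quotient becomes finite. In that case let
$\ell$ be $\log_2$ of the order for the second part. It starts at no more than
$b^{t+2}$ by Lemma~\ref{lem:peel}. So the quotient becomes trivial except with
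probability $b^{t+2}\eta$.

Finally, $Y$ and all links are spherical except with probability $(1+b)\xi$. By
Lemma~\ref{lem:peel}, the box $(Y,W)$ fails to be spherical with probability at
most
\[
 (1+b+2b^2)\xi+2b^{t+2}\eta\le b^{6t+5}\eta+b^{6t+5}\eta\le b^{6(t+1)}\eta .
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:technical}]
Take $M=14\delta^{-3}D\ln n$, so that $\eta=n^{-7D}$. By~\eqref{eq:condition},
every box $(V_i)_{i\in J}$ with $1\le|J|\le D$ is large. There are at most $k^D$
such boxes. By Lemma~\ref{lem:main} they are all spherical except with
probability $k^Db^{6D}n^{-7D}\le n^{-D}$. This event does not depend on the
field. Now apply Lemmas~\ref{lem:extend} and~\ref{lem:design}.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Dense Graphs}

We first prove the matching upper bound on degree. A typical face with slightly
more than $L$ vertices cannot be extended, but there are faces of size almost
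$2L$. We need to show that such exceptional faces do not obstruct a refutation.
Both upper bounds below use the identity
\begin{equation}\label{eq:branch}
 x_\gamma=x_\gamma\Bigl(1-\sum_{v\in V_i}x_v\Bigr)+\sum_{v\in V_i}x_\gamma x_v .
\end{equation}

\begin{lemma}\label{lem:upper}
Let $0<\varepsilon<1$ be constant, let $L,b\to\infty$, and let
$k\ge(2+\varepsilon)L$. Then asymptotically almost surely $\IS(G,k)$ has a
refutation of degree at most $(1+\varepsilon)L$ over every field.
\end{lemma}

\begin{proof}
Put $h=\lfloor\varepsilon L/8\rfloor$, $r=\lfloor(1+\varepsilon)L/h\rfloor$,
$c=\lfloor(2+\varepsilon)L/h\rfloor$ and $w=rh$. Then $2\le r<c=O(1)$, and for
large $L$
\begin{equation}\label{eq:params}
 (r-1)h\ge(1+3\varepsilon/4)L,\qquad (ch-1)/2\ge(1+3\varepsilon/8)L .
\end{equation}
We use only the first $ch$ blocks, arranged in $c$ \emph{groups} of $h$ blocks.
For a family of faces in these blocks, let $u$ be the number of vertices in its
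union, and let $e$ be the number of pairs of vertices that lie in a common
member. We claim that for every constant $K$, asymptotically almost surely every
family of at most $K$ faces with $u\ge L$ satisfies
\begin{equation}\label{eq:density}
 e<(1+\varepsilon/4)Lu .
\end{equation}
To see this, record for each block which members meet it and which of them agree
there. There are at most $(K+1)^{Kch}=2^{O(L)}$ such patterns, and the pattern
determines $u$ and~$e$. A pattern violating~\eqref{eq:density} is realized by
faces with probability at most $b^up^e\le b^{-\varepsilon L/4}$. The claim
follows since $b\to\infty$.

Now suppose that over some field there is no refutation of degree~$w$. Call a
set $\gamma$ of at most $w$ vertices \emph{alive} if $x_\gamma$ cannot be
derived in degree~$w$. The empty set is alive, alive sets are faces, and their
subsets are alive. By~\eqref{eq:branch}, an alive face with fewer than $w$
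vertices has an alive extension to any further block.

Let $\mathcal F_0$ consist of one alive face covering $r$ groups. To obtain
$\mathcal F_{j+1}$ from $\mathcal F_j$, consider each $\gamma\in\mathcal F_j$,
each group covered by $\gamma$, and each group not covered by~$\gamma$. Delete
the vertices of the former group, extend to an alive face that covers the
latter, and add the result to the family. Then $|\mathcal F_j|\le(1+c^2)^j$. Let
$u_j$ and $e_j$ be the counts for~$\mathcal F_j$.

When a new vertex first appears, it shares a face with $(r-1)h$ earlier
vertices. Hence $e_j\ge(r-1)h(u_j-w)$, and \eqref{eq:params}
and~\eqref{eq:density} give $u_j<4w/\varepsilon$. On the other hand, every
vertex of $\mathcal F_j$ shares a face of $\mathcal F_{j+1}$ with some vertex in
each of the other $ch-1$ blocks. Hence $e_{j+1}\ge u_j(ch-1)/2$, which gives
\[
 u_{j+1}>\frac{1+3\varepsilon/8}{1+\varepsilon/4}\,u_j .
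\]
Since $u_0=w$, these two bounds contradict each other after a number of steps
$T$ that depends only on~$\varepsilon$. So it suffices to
have~\eqref{eq:density} for a constant $K\ge(1+c^2)^T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dense}]
We may assume $\varepsilon<1$. Apply Theorem~\ref{th:technical} with
$\delta=1/L$. For $D\le L$ we have $(1-\delta)^{-D}\le4$,
so~\eqref{eq:condition} holds for
\begin{equation}\label{eq:D}
 D=\left\lfloor\log_{1/p}\frac{b}{56L^4\ln n}\right\rfloor=(1-o(1))L .
\end{equation}
Lemma~\ref{lem:upper} applies with every smaller positive constant in place
of~$\varepsilon$. This proves part~1.

For the size lower bound, keep $b'=\lceil\sqrt b\,\rceil$ random vertices in
each block and set all other variables to~$0$. What remains is the same system
for a random graph with blocks of size~$b'$. As in~\eqref{eq:D}, with
probability $1-o(1)$ it requires degree $D'=(1/2-o(1))L$ over every field. By
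Markov's inequality, asymptotically almost surely $G$ is such that this holds
for at least half of the restrictions. A monomial of degree at least $D'$
survives the restriction with probability at most $(b'/b)^{D'}$. Hence every
refutation for such a graph has at least
\[
 \tfrac12(b/b')^{D'}=b^{(1/4-o(1))L}
\]
monomials.

For the size upper bound, the expected number of $[j]$-faces is
$b^{\,j-j(j-1)/(2L)}$. This is at most $b^{L/2+1}$ for all $j$, and it is $o(1)$
for $j=k_0=\lceil(2+\varepsilon)L\rceil$. So asymptotically almost surely there
is no $[k_0]$-face, and the total number of $[j]$-faces with $j<k_0$ is at most
$b^{(1/2+o(1))L}$. Using~\eqref{eq:branch}, derive $x_\gamma$ for all these
faces in order of decreasing size. Each costs $\mathrm{poly}(b,L)$ monomials,
and the last one is $x_\emptyset=1$.
\end{proof}

\subsection{Sparse Graphs}

To use Theorem~\ref{th:ips} we need few variables, so we make the blocks very
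small. Boxes need no longer be spherical, and we turn to the reduction operators
of~\cite{Raz98,AR03}. The proof below follows that of the main theorem
in~\cite{MN15}, including the definition of closure as a union, which is
credited there to Filmus. The difference is that we keep only the edge axioms
inside the current set of blocks. This avoids dividing by the overlap parameter
of~\cite{MN15}, which here would grow with the degree of the graph.

\begin{lemma}\label{lem:sparse}
Suppose that every non-empty set $J$ of at most $s$ blocks spans fewer than
$0.4\,b|J|$ edges. Then every refutation of $\ISC(G,k)$ over every field has
degree at least $D=\lfloor s/10\rfloor$.
\end{lemma}

\begin{proof}
Call $i\in J$ \emph{free in $J$} if some vertex of $V_i$ has no neighbour
in~$V_J$. If $0<|J|\le s$, then fewer than $0.8\,b|J|$ vertices of $V_J$ have a
neighbour in $V_J$. So more than $|J|/5$ blocks are free in~$J$.

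For $|T|\le D$, call $J$ \emph{$T$-stuck} if $T\subseteq J$, $|J|\le s$, and no
block of $J\setminus T$ is free in~$J$. The set $T$ is $T$-stuck, and every
$T$-stuck set has size at most $5|T|\le s/2$. A block that is not free in a set
is not free in any superset. So the union of two $T$-stuck sets is $T$-stuck,
and there is a largest one, which we denote by $\cl(T)$. We have
$\cl(\emptyset)=\emptyset$. Moreover,
\begin{equation}\label{eq:closure}
 T'\subseteq\cl(T),\ |T'|\le D\quad\Longrightarrow\quad\cl(T')\subseteq\cl(T),
\end{equation}
because $\cl(T')\cup\cl(T)$ is $T$-stuck. For a monomial $m$ of degree at most
$D$, let $\cl(m)$ be the closure of the set of blocks it mentions.

Let $I_J$ be the ideal of polynomials that vanish on all Boolean assignments
whose restriction to $V_J$ is the indicator of a $J$-face. Order monomials first
by degree and then lexicographically. A monomial is \emph{irreducible} modulo
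$I_J$ if it is not the leading monomial of a member of~$I_J$. Let $R_J(P)$ be
the unique linear combination of irreducible monomials congruent to $P$
modulo~$I_J$. Define $R(m)=R_{\cl(m)}(m)$ for monomials of degree at most $D$,
and extend $R$ linearly. Then $R(1)=1$ and $\deg R(m)\le\deg m$. Also, $R(m)$
mentions only blocks in $\cl(m)$, as one sees from uniqueness by setting all
other variables to~$0$. We claim that
\begin{equation}\label{eq:stable}
 R(m)=R_J(m)\qquad\text{whenever $\cl(m)\subseteq J$ and $|J|\le s$.}
\end{equation}

If $J\ne\cl(m)$, then $J$ is not stuck, so some block not mentioned by $m$ is
free in~$J$. This block lies outside $\cl(m)$. Choose a vertex in it with no
neighbour in $V_J$, remove the block from $J$, and repeat. This produces a
$(J\setminus\cl(m))$-face with no edges to $V_{\cl(m)}$. Substituting its
indicator for the variables in $V_{J\setminus\cl(m)}$ maps $I_J$ into
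$I_{\cl(m)}$. The substitution preserves any leading monomial that mentions only
blocks in $\cl(m)$, since the other monomials can only vanish or decrease. Hence
the monomials of $R(m)$ are irreducible also modulo $I_J$, which
proves~\eqref{eq:stable}.

Now consider a derivation of degree less than $D$, with $\bar x$ replaced by
$1-x$. An axiom $P$ in it mentions a set $T$ of fewer than $D$ blocks and lies
in~$I_T$. By \eqref{eq:closure} and~\eqref{eq:stable}, $R(P)=R_{\cl(T)}(P)=0$.
Next let $\deg m<D$, let $x$ be a variable, and put $J=\cl(xm)$.
By~\eqref{eq:closure}, $J$ contains $\cl(m)$, and it contains $\cl(xm')$ for
every monomial $m'$ of $R(m)$. Therefore
\[
 R(xR(m))=R_J(xR_J(m))=R_J(xm)=R(xm).
\]
By linearity, $R(P)=0$ implies $R(xP)=0$. So $R$ annihilates every line, and $1$
is not derived.
\end{proof}

\begin{lemma}\label{lem:random}
Let $b\ge3$, $\kappa=kq\ge1$ and
$s=\bigl\lfloor(8e\kappa b)^{-15/b}/(4bq)\bigr\rfloor$. If $s\to\infty$, then
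the hypothesis of Lemma~\ref{lem:sparse} holds asymptotically almost surely.
\end{lemma}

\begin{proof}
The expected number of edges spanned by $j\le s$ blocks is at most
$j^2b^2q/2\le jb/8$. By~\eqref{eq:chernoff}, the probability that some $j$
blocks span at least $0.4\,bj$ edges is at most $f(j)^j$, where
\[
 f(j)=\frac{ek}{j}(4jbq)^{0.4b}=4e\kappa b\,(4jbq)^{0.4b-1}.
\]
Since $0.4b-1\ge b/15\ge1/5$, we have $f(s)\le1/2$ and
$f(j)\le\frac12(j/s)^{1/5}$. Hence $\sum_{j\le s}f(j)^j=O(s^{-1/5})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sparse}]
For part~1, keep the first $\lambda$ vertices of each block and set all other
variables to false. The restricted formula has $k\lambda$ variables and
width~$\lambda$. Apply Lemma~\ref{lem:random} with block size~$\lambda$. As
$\kappa\le e^\lambda$, we get $s=\Omega(1/(q\lambda))$. Moreover
$s/\lambda\to\infty$, because $q\lambda^2\le kq^2\lambda^3\to0$.
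Lemma~\ref{lem:sparse} and Theorem~\ref{th:ips} now give size
\[
 \exp\bigl(\Omega(s^2/(k\lambda))\bigr)=\exp\bigl(\Omega(1/(kq^2\lambda^3))\bigr).
\]
For part~2, keep three vertices in each block. Then $\kappa$ is bounded and
$s=\Omega(n)$, and we conclude in the same way.
\end{proof}

Pang~\cite{Pan26} has shown that if a CNF formula of width $W$ in $N$ variables
has no degree-$D$ PC refutation over $\F_2$, where $D\ge32W$, then it requires
size $\exp(\Omega(D^2/N))$ in resolution over parities. Using this in place of
Theorem~\ref{th:ips} shows that the bounds of Theorem~\ref{th:sparse} hold for
that proof system too.

\section{Concluding Remarks}\label{sec:concl}

We have determined the polynomial calculus degree of independent set formulas on
dense random graphs asymptotically. On sparse random graphs we have determined
their PCR size up to a polylogarithmic factor in the exponent. Three gaps
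remain.

The most important is PCR size on $G(n,1/2)$. The degree is too small for
Theorem~\ref{th:ips} to apply, and the restriction in the proof of
Theorem~\ref{th:dense} does not remove products of negated variables. We do not
know a superpolynomial lower bound in this setting.

The second is the constant in the exponent of the PC size, which lies between
$1/4$ and~$1/2$. We expect backtracking to be optimal. One way to prove this
would be a version of Lemma~\ref{lem:main} that tolerates the adversarial
removal of a tiny fraction of the large faces.

Finally, Theorem~\ref{th:sparse} gives nothing once $k$ reaches the square of
the independence number. As for the weak pigeonhole principle, this is where the
size-degree relation stops being useful, and a different argument is needed.

\end{document}
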